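\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\key}{key}
\DeclareMathOperator{\name}{name}
\DeclareMathOperator{\Up}{Up}
\DeclareMathOperator{\pack}{pack}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\st}{st}
\newcommand{\Ent}{\mathbb H}
\newcommand{\MI}{\mathbb I}

\title{Adjacency Labeling Schemes of Size $\log n+\Theta(k\log k)$\\ for Graphs of Treewidth $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gavoille and Labourel (ESA 2007) asked whether $n$-vertex graphs of treewidth at most $k$ have adjacency labels of $\log n+O(k)$ bits. The best known bound for fixed $k$, due to Rotbart (2026), is $\log n+2^{O(k^3)}\log\log^\ast n$. We show that $\log n+O(k\log k)$ bits suffice. Thus every family of bounded treewidth has induced-universal graphs with $O(n)$ vertices. We also show that $\log n+(1-o(1))k\log k$ bits are necessary for all $n\ge 2^{4k+1}$, so the answer to the question is negative. More generally, for all $n>k\ge1$ the optimal label size is $\log n+\Theta(k\log(1+\mu))$, where $\mu=\min\{k,\log n/\log(k+1)\}$.

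The upper bound arranges a hierarchy of clusters so that the way in which a cluster meets the rest of the graph has a very short description. The lower bound is an entropy argument.
\end{abstract}

\section{Introduction}

An \emph{adjacency labeling scheme}, or \emph{labeling scheme} for short, represents each graph of a family by giving its vertices distinct binary labels. A decoder, which is the same for the whole family, receives two labels and must tell whether the two vertices are adjacent. The \emph{size} of the scheme is the length of its labels on graphs with $n$ vertices. The possible labels, joined whenever the decoder answers yes, form an \emph{induced-universal graph}: one that contains every $n$-vertex member of the family as an induced subgraph. Conversely, every such graph gives a scheme~\cite{KNR92}.

We write $u(n,k)$ for the least number of vertices in an induced-universal graph for the $n$-vertex graphs of treewidth at most $k$. The optimal label size for this family is $\lceil\log u(n,k)\rceil$, and we ask by how much it exceeds $\log n$.

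\subsection{Previous Work}

For forests, Alstrup, Dahlgaard and Knudsen~\cite{ADK17} proved that $u(n,1)=O(n)$. For general $k$, Gavoille and Labourel~\cite{GL07} gave a scheme of size $\log n+O(k\log\log(n/k))$ and a lower bound of $\log n+\Omega(k)$, and they asked whether the lower bound is attained. Recently Rotbart~\cite{Rot26a} obtained size $\log n+2^{O(k^3)}(\log\log^\ast n+1)$. That paper leaves open, for every $k\ge2$, whether the additive term can be made independent of $n$, and it asks for a polynomial dependence on $k$.

Less is known for larger families. Planar graphs have labels of size $(1+o(1))\log n$~\cite{DEGJMM21}, recently improved to $\log n+O(\log\log n)$~\cite{Rot26b}, and $(1+o(1))\log n$ bits suffice for every proper minor-closed family~\cite{DGJMMW26}.

The known lower bounds for these families come from counting, or from small sets of graphs that cannot overlap much; see Gavoille and Jacques~\cite{GJ25}. There are at most $(k2^kn)^n$ labeled graphs of treewidth at most $k$~\cite{BNS18}, so counting gives no more than $\log n+O(k)$. Lower bounds that beat counting are known for families constructed for that purpose~\cite{HH22,BDSZZ23}.

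\subsection{Our Contribution}

We determine the additive term up to an absolute constant factor, for all values of $n$ and $k$.

\begin{theorem}\label{thm:main}
For all integers $n>k\ge1$,
\[
\log u(n,k)=\log n+\Theta\bigl(k\log(1+\mu)\bigr),\qquad\text{where }\mu=\min\Bigl\{k,\frac{\log n}{\log(k+1)}\Bigr\}.
\]
In particular, graphs of treewidth at most $k$ admit a labeling scheme of size $\log n+O(k\log(k+1))$.
\end{theorem}

\begin{corollary}\label{cor:universal}
The $n$-vertex graphs of treewidth at most $k$ have an induced-universal graph with $(k+1)^{O(k)}n$ vertices.
\end{corollary}

To our knowledge, a linear bound is new even for outerplanar graphs. The lower bound has the following explicit form.

\begin{theorem}\label{thm:lower}
For all integers $k\ge3$, $1\le d\le k$ and $n\ge 2k^{4d}$,
\[
\log u(n,k)\ge\log n+(k-2)\log d-4d\log k-6.
\]
\end{theorem}

With $d=\lfloor k/\log k\rfloor$, this is $\log n+k\log k-k\log\log k-O(k)$ for all $n\ge2^{4k+1}$. Hence there is no labeling scheme of size $\log n+O(k)$, even if $n$ is arbitrarily large compared with $k$. Theorem~\ref{thm:main} also shows that the term $k\log\log n$ of~\cite{GL07} has the right order when $(\log n)^\varepsilon\le k\le2^{(\log n)^{1-\varepsilon}}$ for a fixed $\varepsilon>0$. As in~\cite{Rot26a}, our scheme uses hash functions whose existence is proved by the probabilistic method, and we make no claim about running times.

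\paragraph{What is new.} In~\cite{GL07,Rot26a} a vertex stores a depth for each of its earlier neighbors. The number of possible depths grows with $n$, and so does the additive term. In our scheme a vertex stores nothing about the levels of its neighbors higher up in the hierarchy. The higher neighbor works out the connection by itself, from the position of the lower vertex and a recursive description of the layout.

\subsection{Our Methods}

We cut a tree decomposition into clusters, each of which shares $O(k)$ vertices, its \emph{ports}, with the rest of the graph. If the clusters are large, ports are rare and can carry additional data without increasing the total number of labels by much. This principle is used in~\cite{ADK17,Rot26a}. From these papers we also take approximate lengths and the placement of intervals by hashing (Section~\ref{sec:prelim}).

The upper bound has two steps. In the first, we give every cluster a position from which its ports can recognize it. We reserve $k^{O(k)}$ positions per cluster, and in exchange a port needs only $\mathrm{poly}(k)\log\log n$ bits of additional data. This gives size $\log n+O(k\log k)$ as long as $\log\log n\le\mathrm{poly}(k)$ (Section~\ref{sec:first}). In the second step, we use that scheme at the bottom of a hierarchy of clusters whose sizes grow like a tower. The children of a cluster are sorted by \emph{type}, and the rounded amounts of space taken by the types form the \emph{profile} of the cluster. The type of a child contains its own profile, so one profile is enough to follow a port through all lower levels. The losses at the levels have a bounded product (Sections~\ref{sec:layout} and~\ref{sec:labels}).

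For the lower bound we let each leaf of a tree of depth $d$ have $k-2$ neighbors, placed at independent random depths above it. The tree has large degree, so the labels at the top $i$ levels say almost nothing about the random choices made at the next level. The label of the leaf must supply this information, and the contributions of the levels add up to $(k-2)\log d$ bits (Section~\ref{sec:lower}). The three tools of Section~\ref{sec:prelim} are variants of known results, and we prove them in the appendix.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, $[m]=\{1,\dots,m\}$, and all constants hidden by $O(\cdot)$ are absolute. An \emph{interval} is a set $[a,b)=\{a,\dots,b-1\}$ with integers $0\le a<b$; it has \emph{start} $a$, \emph{end} $b$ and \emph{length} $b-a$. The decoder knows $n$ and $k$,\footnote{For the bound $\log n+O(k\log(k+1))$ it need not be given $n$. Round $n$ up to a power of two by adding isolated vertices, and pad the labels to length $\log n+c_k$ for a suitable constant $c_k$. The length then reveals $n$.} and we bound $u(n,k)$ by counting the possible labels. A scheme for $n$ vertices also serves for fewer vertices. Throughout,
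\[
\kappa=3(k+1).
\]

\subsection{Clusters}

Let $G$ have $n$ vertices and treewidth at most $k$. It has a tree decomposition of width at most $k$ with at most $n$ nodes. By splitting nodes of large degree we obtain one whose tree $T$ has maximum degree at most $3$ and at most $2n$ nodes. For $v\in V(G)$, let $T(v)$ be the subtree formed by the nodes whose bags contain $v$.

\begin{definition}
A \emph{cluster} in a tree is a subtree that is joined to the rest of the tree by at most three edges, its \emph{exits}. Let $C$ be a cluster in $T$. A vertex $v$ is \emph{inner} to $C$ if $T(v)\subseteq C$. It is a \emph{port} of $C$ if $T(v)$ meets $C$ and $v$ is not inner to $C$. The set of ports is denoted by $\partial C$.
\end{definition}

The subtree of a port contains an exit, so $|\partial C|\le\kappa$. If $x$ is inner to $C$, then every neighbor of $x$ is inner to $C$ or is a port of $C$. Partitions of the following kind go back to Frederickson~\cite{Fre85}.

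\begin{lemma}[clusters]\label{lem:clusters}
For every $t\ge1$, a tree with at most $m$ nodes and maximum degree at most $3$ can be partitioned into at most $\max\{1,m/t\}$ clusters of at most $8t$ nodes each.
\end{lemma}

Contracting the clusters gives a tree of maximum degree at most $3$, so the lemma can be iterated. For parameters $t_1,\dots,t_L$ with product at least $2n$ this gives a \emph{hierarchy} of clusters in $T$. The clusters of level $0$ are the nodes. A cluster of level $i\ge1$ is the union of at most $8t_i$ clusters of level $i-1$, its \emph{children}. There are at most $\max\{1,2n/(t_1\cdots t_i)\}$ clusters of level $i$, so the only cluster of level $L$ is $T$. The \emph{level} of a vertex is the least $i\ge1$ such that it is inner to a cluster of level $i$, and this cluster is its \emph{home}. Adjacent vertices of the same level have the same home.

\subsection{Names and Chains}

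The next lemma is essentially the scheme of~\cite{GL07}. We derive it from tree decompositions of logarithmic depth, which are also used in~\cite{DGJMMW26}.

\begin{lemma}[names]\label{lem:names}
Let $m\ge4$, let $H$ be a graph with at most $m$ vertices and treewidth less than $\kappa$, and let $H'$ be a spanning subgraph of $H$. There are a linear order $\prec$ on $V(H)$, distinct positive integers $\key(v)\le(\kappa m)^{O(1)}$, and strings $\name(v)$ of $\log m+O(\kappa(\log\kappa+\log\log m))$ bits with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The set $\Up(v)$ of neighbors of $v$ in $H$ that precede $v$ has fewer than $3\kappa$ elements.
\item From $\name(v)$, $m$ and $\kappa$ one can compute $\key(v)$, the keys of the vertices of $\Up(v)$ in the order $\prec$, and which of these vertices are adjacent to $v$ in $H'$.
\end{enumerate}
In particular the names are distinct, and two names determine adjacency in $H'$.
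\end{lemma}

Let a cluster $C$ be partitioned into clusters $D_1,\dots,D_p$. The \emph{core} of this partition is $X=\bigcup_j\partial D_j\setminus\partial C$. It consists of the vertices that are inner to $C$ but to no $D_j$. Let $H$ be the graph on $X$ obtained by making each set $\partial D_j\setminus\partial C$ a clique. These sets are the bags of a tree decomposition of $H$ on the tree obtained from $C$ by contracting each $D_j$, so $H$ has treewidth less than $\kappa$. Two adjacent vertices of $G[X]$ share a bag in some $D_j$, so $G[X]\subseteq H$.

We always apply Lemma~\ref{lem:names} to a core with this $H$ and with $H'=G[X]$. The \emph{chain} of $D_j$ is the list $(y_1,\dots,y_r)$ of the vertices of $\partial D_j\setminus\partial C$ in the order $\prec$. It has length $r\le\kappa$, and since it is a clique of $H$,
\begin{equation}\label{eq:chain}
y_a\in\Up(y_b)\qquad\text{for all }a<b.
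\end{equation}

\subsection{Packing Intervals}

The last tool places intervals so that each can be found from a key and a short string, which we call a \emph{hint}. It combines the approximate lengths of~\cite{ADK17} with the slot graphs and slot structures of~\cite{Rot26a}, which are related to $d$-ary cuckoo hashing~\cite{FPSS05}.

\begin{lemma}[packing]\label{lem:pack}
For every integer $Q\ge4$ and every $0<\varepsilon\le1$ there is a function $\pack$, mapping a key in $[Q]$ and a hint to an interval, with the following property. Let $K\subseteq[Q]$, and let $z(q)$, $q\in K$, be positive integers with sum $Z\le Q$. Then there are hints $a(q)$ of $O(\log\log Q+\log(1/\varepsilon))$ bits such that the intervals $\pack(q,a(q))$, $q\in K$, are pairwise disjoint, and $\pack(q,a(q))$ has length at least $z(q)$ and end at most $(1+\varepsilon)Z$.
\end{lemma}

\section{A First Scheme}\label{sec:first}

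In this section we prove a bound that is good enough when $n$ is not too large in terms of $k$.

\begin{theorem}\label{thm:first}
For $n\ge4$ we have $u(n,k)\le n\,(\kappa+\log\log n)^{O(\kappa)}$.
\end{theorem}

Let $B=\lceil c\kappa^3(\log\kappa+\log\log n)\rceil$ for a large absolute constant $c$, and let $t=2^B$. If $2n\le t$, then $\log\log n\le\log B$, and Lemma~\ref{lem:names} with $H=H'=G$ proves the theorem. Assume that $2n>t$. Partition $T$ into $m\le2n/t$ clusters of at most $8t$ nodes. The core $X$ of this partition is the set of all ports, and we apply Lemma~\ref{lem:names} to it with the bound $|X|\le\lfloor2\kappa n/t\rfloor\le n$.

\subsection{Boxes}

A port $v$ should recognize the clusters whose chain contains it. If the clusters are sorted lexicographically by their chains, these clusters form one interval for every prefix of a chain that ends in $v$. There may be $2^{\Omega(k)}$ such prefixes, which is too many. We therefore repeat the same arrangement after every prefix of a given length that ends in $v$, and leave most of the positions unused.

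For $j=\kappa,\kappa-1,\dots,1$ and $y\in X$ we define the \emph{box} $(y,j)$, a possibly empty range of positions starting at $0$. It has two parts.
\begin{enumerate}[label=(B\arabic*)]
\item If $j<\kappa$, take all non-empty boxes $(y',j+1)$ with $y\in\Up(y')$. Apply Lemma~\ref{lem:pack} with $\varepsilon=1$ to their lengths and the keys $\key(y')$, and let $a(y',y,j)$ be the hints. Put a copy of the box $(y',j+1)$ at the start of $\pack(\key(y'),a(y',y,j))$.
\item After all these intervals, add one position, a \emph{cell}, for every cluster whose chain has length $j$ and ends in $y$.
\end{enumerate}
The \emph{root box} is built in the same way from all non-empty boxes $(y,1)$, with hints $a(y)$, and from one cell for every cluster with an empty chain.

Let $Z_j$ be the total length of the boxes $(y,j)$, $y\in X$, and let $Z_0$ be the length of the root box. A box is copied directly into fewer than $3\kappa$ boxes. Hence $Z_\kappa\le m$ and $Z_j\le m+6\kappa Z_{j+1}$ for $0\le j<\kappa$, which gives
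\begin{equation}\label{eq:boxes}
Z_j\le m(7\kappa)^{\kappa-j}.
\end{equation}
So one value $Q=(\kappa n)^{O(1)}(7\kappa)^\kappa$ serves for all uses of Lemma~\ref{lem:pack}, and every hint has $O(\log\kappa+\log\log n)$ bits.

A \emph{route} is a non-empty sequence $\sigma=(y_1,\dots,y_j)$ for which all the hints $a(y_1)$ and $a(y_{i+1},y_i,i)$, $1\le i<j$, exist. Following it from the root box leads to a copy of the box $(y_j,j)$. Let $I(\sigma)$ be the interval of the root box that was reserved for this copy. It is determined by the keys and hints along $\sigma$: take the last packed interval and shift it by the starts of the previous ones.

By~\eqref{eq:chain} and (B2), every non-empty prefix of a chain is a route. For a cluster $C$, let $\pos(C)$ be the position of its cell in the copy to which its own chain leads; for an empty chain this is the root box. Distinct clusters get distinct positions.

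\begin{lemma}\label{lem:route}
For a route $\sigma$, we have $\pos(C)\in I(\sigma)$ if and only if $\sigma$ is a prefix of the chain of $C$.
\end{lemma}
\begin{proof}
The intervals along a route are nested, which gives the ``if'' part. If $\sigma$ and the chain differ in some entry, then at the first difference they enter disjoint intervals in the same copy of a box. If the chain is a proper prefix of $\sigma$, then $\pos(C)$ lies in part (B2) of a copy of a box, while $I(\sigma)$ lies in part (B1) of that copy.
\end{proof}

\subsection{The Labels}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
A vertex $v\in X$ stores $\name(v)$ and a table of the hints $a(y)$ and $a(y',y,j)$ for all $y,y'\in\Up(v)\cup\{v\}$ and $j<\kappa$, with a blank for each hint that does not exist. The table has $O(\kappa^3)$ entries. So the number of such labels is at most
\[
\frac{2\kappa n}{t}\,2^{O(\kappa^3(\log\kappa+\log\log n))},
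\]
where the hidden constant does not depend on $c$. For large $c$ this is at most $n$.

Every other vertex $x$ is inner to a cluster $C$. It stores $\pos(C)$ and $\kappa$ bits, the $j$-th of which says whether $x$ is adjacent to the $j$-th vertex of the chain of $C$. It also stores its name from Lemma~\ref{lem:names}, applied to the graph induced by the at most $8\kappa t$ inner vertices of $C$. By~\eqref{eq:boxes}, the number of such labels is at most
\[
\frac{2n}{t}(7\kappa)^\kappa\cdot2^\kappa\cdot8\kappa t\,(\kappa B)^{O(\kappa)}=n\,(\kappa+\log\log n)^{O(\kappa)}.
\]

For two vertices of $X$, the names decide adjacency. Two vertices outside $X$ are adjacent if and only if they store the same position and their names say so. Finally, let $v\in X$ and let $x$ be inner to $C$. From the label of $v$ the decoder computes $I(\sigma)$ for all routes $\sigma$ that end in $v$ and lie in $\Up(v)\cup\{v\}$. It answers yes if, for one of them, $\pos(C)\in I(\sigma)$ and bit number $|\sigma|$ of $x$ is set. By Lemma~\ref{lem:route} and~\eqref{eq:chain}, $\pos(C)$ lies in such an interval with $|\sigma|=j$ exactly when $v$ is the $j$-th vertex of the chain of $C$. All neighbors of $x$ in $X$ belong to this chain, so the answer is correct.
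\end{proof}

\section{The Layout}\label{sec:layout}

In this section and the next we remove the dependence on $n$.

\begin{theorem}\label{thm:upper}
For all $n,k\ge1$ we have $u(n,k)\le\kappa^{O(\kappa)}n$.
\end{theorem}

\subsection{Parameters}

We may assume that $n\ge4$. Let $b_1$ be the least power of two that is at least $(c'\kappa)^\kappa$, where $c'\ge32$ is a large absolute constant, and let
\[
b_{i+1}=2^{b_i^2},\qquad\theta_i=2^{b_i^5}.
\]
Note that $b_i\ge32^i$. Let $\nu$ be the power of two with $2n\le\nu<4n$, and let $L\ge1$ be least with $\nu\le\theta_1\cdots\theta_{L-1}\theta_L^2$. If $L=1$, then $\log\log n=O(\kappa\log\kappa)$, and Theorem~\ref{thm:first} gives Theorem~\ref{thm:upper}. From now on $L\ge2$.

Put $t_i=\theta_i$ for $i<L$, and $t_L=\nu/(t_1\cdots t_{L-1})$. These are powers of two, and by the choice of $L$,
\begin{equation}\label{eq:t}
\theta_{i-1}\le t_i\le\theta_i^2,\qquad\text{and hence}\qquad\log\log t_i\le5b_{i-1}^2+1\qquad(2\le i\le L).
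\end{equation}
We take the hierarchy with parameters $t_1,\dots,t_L$ and number the ports of every cluster arbitrarily by distinct elements of $[\kappa]$. Let
\[
m=\nu/t_1,\qquad s_1=g_1=1,\qquad s_i=t_2\cdots t_i,\qquad g_i=s_i/b_{i-1}^2\qquad(2\le i\le L).
\]
There are at most $m/s_i$ clusters of level $i\ge1$. We call $g_i$ the \emph{grain} of level $i$. Since $t_i\ge b_{i-1}^2$, the grain $g_i$ is a multiple of $s_{i-1}$, and thus of $g_{i-1}$.

For every cluster $C$ of level $i\ge2$, the core of its partition into children is the set of vertices of level $i$ with home $C$. We apply Lemma~\ref{lem:names} to it with the bound $8\kappa t_i$. This gives names to these vertices and chains to the children of $C$.

\subsection{Types and Profiles}

\begin{definition}\label{def:type}
A \emph{wiring} is a function from $[\kappa]$ to $\{\bot\}\cup(\{\mathsf{out},\mathsf{in}\}\times[\kappa])$. There is one \emph{profile} of level $1$, and its \emph{length} is $1$. A \emph{type} of level $i$ is a pair consisting of a profile of level $i$ and a wiring. A \emph{profile} of level $i\ge2$ is a function from the types of level $i-1$ to $\{0,1,\dots,b_{i-1}^3\}$, and its \emph{length} is $g_i$ times the sum of its values.
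\end{definition}

The types of each level are put in a fixed order, which does not depend on $G$.

\begin{lemma}\label{lem:types}
There are at most $b_i$ types of level $i$.
\end{lemma}
\begin{proof}
There are $(2\kappa+1)^\kappa\le b_1$ wirings, which settles $i=1$. For $i\ge2$ and $b=b_{i-1}\ge32$, induction bounds the number of types by $b_1(b^3+1)^b\le b^{4b+1}\le2^{b^2}=b_i$.
\end{proof}

We now give every cluster $C$ of level at least $1$ a profile, whose length we denote by $\ell(C)$. A cluster of level $1$ gets the only profile of its level. For a cluster $C$ of level $i\ge2$, we place the children in $[0,\ell(C))$ and define the profile as follows.
\begin{enumerate}[label=(L\arabic*)]
\item Let $D$ be a child of $C$. Its wiring maps $a$ to $(\mathsf{out},a')$ if port $a$ of $D$ is port $a'$ of $C$, to $(\mathsf{in},j)$ if port $a$ of $D$ is the $j$-th vertex of the chain of $D$, and to $\bot$ if $D$ has no port $a$. The type of $D$ consists of its profile and this wiring. Children of the same type have the same length, and their chains have the same number of entries.
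\item Fix a type $\gamma$ that occurs, and let $r$ be the number of entries in its chains. For every prefix $\sigma$ of the chain of a child of type $\gamma$ we define a number $z_\gamma(\sigma)$, longer prefixes first. If $|\sigma|=r$, it is the number of children of type $\gamma$ with chain $\sigma$. If $|\sigma|<r$, apply Lemma~\ref{lem:pack} with $\varepsilon_i=2^{-i-1}/\kappa$ to the prefixes of the form $(\sigma,y)$, with keys $\key(y)$ and sizes $z_\gamma(\sigma,y)$. Let $a_\gamma(\sigma,y)$ be the hints, and let $z_\gamma(\sigma)$ be the largest end of the packed intervals.
\item Define $I_\gamma(\emptyset)=[0,z_\gamma(\emptyset))$, and let $I_\gamma(\sigma,y)$ be $\pack(\key(y),a_\gamma(\sigma,y))$ shifted by the start of $I_\gamma(\sigma)$. The elements of $I_\gamma(\emptyset)$ are called \emph{slots}. For $|\sigma|=r$, give the children of type $\gamma$ with chain $\sigma$ distinct slots in $I_\gamma(\sigma)$.
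\item The \emph{zone} of $\gamma$ consists of its slots in order, each taking as many positions as the length of the profile in $\gamma$. It is padded to the next multiple of $g_i$. A type that does not occur has an empty zone. The zones are concatenated in the order of the types, and the profile of $C$ maps each type to the length of its zone divided by $g_i$.
\end{enumerate}
The intervals $I_\gamma(\sigma,y)$ for a fixed $\sigma$ are disjoint subsets of $I_\gamma(\sigma)$. Therefore
\begin{equation}\label{eq:slot}
\text{a child of type $\gamma$ has its slot in $I_\gamma(\sigma)$}\iff\text{$\sigma$ is a prefix of its chain.}
\end{equation}
Since $(1+\varepsilon_i)^\kappa\le1+2^{-i}$, the number $z_\gamma(\sigma)$ is at most $1+2^{-i}$ times the number of children in~\eqref{eq:slot}. In particular, all sums of sizes in (L2) are at most $16t_i$, and one value $Q=(\kappa t_i)^{O(1)}$ serves for the whole level. By~\eqref{eq:t}, every hint of level $i$ has $O(b_{i-1}^2)$ bits.

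\begin{lemma}[size]\label{lem:size}
The function defined in (L4) is a profile, and $\ell(T)\le2m$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:types} there are at most $b_{i-1}$ zones, so
\begin{equation}\label{eq:length}
\ell(C)\le(1+2^{-i})\sum_{D\text{ child of }C}\ell(D)+b_{i-1}g_i,\qquad\text{where }b_{i-1}g_i=s_i/b_{i-1}.
\end{equation}
Induction gives $\ell(C)\le32^{i-1}s_i$, because the right side is at most $16t_i\cdot32^{i-2}s_{i-1}+s_i$. Hence every value in (L4) is at most $32^{i-1}b_{i-1}^2\le b_{i-1}^3$.

Let $N_i$ be the total length of the clusters of level $i$. Then $N_1\le m$, and summing~\eqref{eq:length} over at most $m/s_i$ clusters gives $N_i\le(1+2^{-i})N_{i-1}+m/b_{i-1}$. So $N_L\le e^{1/2}m(1+\sum_{i\ge1}32^{-i})\le2m$.
\end{proof}

\subsection{Following a Port}

Place $T$ at position $0$, and every other cluster of level at least $1$ in its slot inside its parent. A cluster $C$ then occupies an interval $[\st(C),\st(C)+\ell(C))\subseteq[0,2m)$. This interval contains those of the children of $C$, and the intervals of one level are disjoint. If $C$ has level $i$, then $\st(C)$ is a multiple of $g_i$. Indeed, the start of its parent and the lengths of the preceding zones are multiples of $g_{i+1}$, and the slots in its zone have length $\ell(C)$, a multiple of $g_i$.

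The next lemma is the reason why a vertex need not store the levels of its neighbors.

\begin{lemma}[descent]\label{lem:descent}
Let $E\subseteq D$ be clusters of levels $j$ and $i$, where $1\le j\le i$. Suppose that $i$, $j$, $\st(E)$, $\st(D)$ and the profile of $D$ are given.
\begin{enumerate}[label=(\alph*)]
\item If $j<i$, these data determine the type, the slot and the start of the child $D'$ of $D$ that contains $E$.
\item Together with the number of a port $v$ of $D$, they determine whether $v$ is a port of $E$ and, if so, its number in $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The position $\st(E)$ lies in the slot of $D'$. The profile gives the boundaries of the zones, and so the zone that contains $\st(E)$. This is the type of $D'$. The type gives the length of the slots in this zone, and a division gives the slot and its start.

(b) We use induction on $i-j$. If $j=i$, then $E=D$. Otherwise let $v$ be port $a$ of $D$. Since $v$ is not inner to $D$, it is not inner to $D'$. If the wiring of $D'$ does not take the value $(\mathsf{out},a)$, then $v$ is not a port of $D'$ either, so $T(v)$ misses $D'$ and $E$. Otherwise the wiring gives the number of $v$ in $D'$. The type of $D'$ contains its profile, so induction applies to $D'$.
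\end{proof}

\section{Labels}\label{sec:labels}

\subsection{The Encoder and the Decoder}

Let $v$ be a vertex of level $i$ with home $C$. Its label starts with $i$, the integer $\st(C)/g_i$, and $\kappa$ \emph{edge bits} that say which ports of $C$ are adjacent to $v$. If $i=1$, the rest is the label of $v$ from Theorem~\ref{thm:first}, applied to the graph induced by the at most $8\kappa t_1$ inner vertices of $C$. If $i\ge2$, the rest consists of:
\begin{itemize}
\item $\name(v)$;
\item the profile of $C$;
\item a \emph{record} for every pair $(\gamma,\sigma)$ such that $\sigma$ ends in $v$ and is a prefix of the chain of a child of $C$ of type $\gamma$. The record contains $\gamma$, the other entries of $\sigma$ as a subset of $\Up(v)$, and the hints $a_\gamma(\sigma')$ for all non-empty prefixes $\sigma'$ of $\sigma$.
\end{itemize}
The records are well defined by~\eqref{eq:chain}. The name of $v$ gives the keys of the entries of $\sigma$ in order, so the label determines $I_\gamma(\sigma)$ for each of its records.

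\begin{lemma}\label{lem:decoder}
The labels are distinct, and two labels determine adjacency.
\end{lemma}
\begin{proof}
The first two fields identify the home. Vertices of the same level with different homes are not adjacent. Vertices of the same level with the same home are told apart, and their adjacency is decided, by the labels from Theorem~\ref{thm:first} or by the names.

Now let $v$ have level $i$ and home $C$, and let $x$ have level $j<i$ and home $E$. As $v$ is not inner to $E$, the two are adjacent if and only if $v$ is a port of $E$ and the corresponding edge bit of $x$ is set. It remains to find out whether $v$ is a port of $E$, and which one.

The decoder knows $\st(E)$, $\st(C)$ and $\ell(C)$, so it knows whether $E\subseteq C$. If not, $E$ and $C$ are disjoint, and $v\notin\partial E$. Otherwise Lemma~\ref{lem:descent}(a) gives the type $\gamma$, the slot and the start of the child $D$ of $C$ that contains $E$. The decoder looks for a record $(\gamma,\sigma)$ of $v$ such that this slot lies in $I_\gamma(\sigma)$.

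If there is none, then $v$ is not in the chain of $D$, by~\eqref{eq:slot}. Since $v$ belongs to the core of $C$, the subtree $T(v)$ then misses $D$, and $v\notin\partial E$. If there is one, then $v$ is entry number $|\sigma|$ of the chain of $D$. Its port number in $D$ is the one that the wiring of $\gamma$ maps to $(\mathsf{in},|\sigma|)$. The profile of $D$ is part of $\gamma$, so Lemma~\ref{lem:descent}(b) finishes the task.
\end{proof}

\subsection{Counting the Labels}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We have $\log\log(8\kappa t_1)=O(\kappa\log\kappa)$. By Lemma~\ref{lem:size} and Theorem~\ref{thm:first}, the number of possible labels of level $1$ is therefore at most
\[
2m\cdot2^\kappa\cdot8\kappa t_1\,\kappa^{O(\kappa)}=\kappa^{O(\kappa)}\nu.
\]
Let $i\ge2$ and $b=b_{i-1}$. By~\eqref{eq:t}, a name has $\log t_i+O(\kappa b^2)$ bits. By Lemma~\ref{lem:types}, a profile takes $b^2$ bits. There are at most $b\,8^\kappa$ records, of $O(\kappa b^2)$ bits each, and $\kappa8^\kappa\le b$. Hence the number of possible labels of level $i$ is at most
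\[
\frac{2m}{g_i}\cdot t_i\cdot2^{O(b^4)}=\frac{2b^2\nu}{t_1\cdots t_{i-1}}\,2^{O(b^4)}\le\nu\,2^{O(b^4)-b^5},
\]
where we used $t_{i-1}=2^{b^5}$. The hidden constants in this line do not depend on $c'$. So for large $c'$ there are at most $2^{-i}\nu$ labels of level $i$. Summing over the levels gives $\kappa^{O(\kappa)}n$ labels, and Lemma~\ref{lem:decoder} completes the proof.
\end{proof}

\subsection{Large Treewidth}

When $k$ is large compared with $n$, we can afford addresses of $O(\log n)$ bits, and a simpler scheme does better.

\begin{proposition}\label{prop:large}
If $k+1\le n\le(k+1)^k$ and $\mu=\log n/\log(k+1)$, then $\log u(n,k)=O(k\log(1+\mu))$.
\end{proposition}
\begin{proof}
Take the hierarchy with all parameters equal to $k+1$ and with $L=\lceil\mu\rceil+1$ levels. The \emph{address} of a node lists the child indices on the way from $T$ down to it, and has $O(\log n)$ bits. The \emph{gates} of a cluster of level at least $1$ are its at most three nodes incident with exits. The only gate of a cluster of level $0$ is its node.

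Root $T$, and let $r(x)$ be the highest node of $T(x)$. Color the vertices greedily from the root down with $k+1$ colors, so that the colors in each bag are distinct. Every edge can be written as $xy$ with $y$ in the bag of $r(x)$. In that case, if $y$ has level $i$, the cluster $D$ of level $i-1$ containing $r(x)$ is a child of the home of $y$, and the bag of some gate of $D$ contains $y$. This is trivial for $i=1$, and for $i\ge2$ it holds because $y$ is a port of $D$.

A vertex $x$ stores its color, its level and the address of $r(x)$, which together identify $x$. For each gate of each child of its home it stores a bit saying whether the bag of that gate contains $x$. Finally, for each color, if $x$ has a neighbor $y$ of that color in the bag of $r(x)$, it stores the level of $y$ and the number of a gate as above.

Given $x$ and $v$, the decoder reads the entry of $x$ for the color of $v$. It checks that the entry exists and contains the level $i$ of $v$, that $r(x)$ and $r(v)$ lie in the same cluster of level $i$, and that the bit of $v$ for the recorded gate is set. The recorded neighbor passes this test. No other vertex does, since a bag contains at most one vertex of each color. Running the test in both directions decides adjacency.

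The labels have $O(\log n+k\log(1+\mu))$ bits. Since $\mu\le k$ and $x/\log(1+x)$ is increasing, $\log n=\mu\log(1+k)\le k\log(1+\mu)$.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

Let $U$ be an induced-universal graph with $N=u(n,k)$ vertices. We use a form of the usual counting argument (compare~\cite{GJ25}). It charges each vertex of a large connected graph about $\log(N/a)$ bits instead of $\log N$.

\begin{lemma}\label{lem:count}
Let $S$ be a tree with $a$ vertices, and let $D\ge1$. There are at most $(2eDN/a)^a$ injective maps from $V(S)$ to $V(U)$ that send edges to edges and whose image induces a graph of maximum degree at most $D$.
\end{lemma}
\begin{proof}
There are at most $\binom Na\le(eN/a)^a$ images. Given the image, there are $a$ choices for one vertex of $S$, and at most $D$ for each further vertex in a traversal of $S$. Finally, $aD^{a-1}\le(2D)^a$.
\end{proof}

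\subsection{A Random Graph}

Let $k,d,n$ be as in Theorem~\ref{thm:lower}, and put
\[
q=k-2,\qquad\Delta=k^4,\qquad m=\bigl\lfloor n/(2\Delta^d)\bigr\rfloor\ge n/(4\Delta^d).
\]
Let $F$ be a forest of $m$ complete $\Delta$-ary trees, with roots at depth $0$ and leaves at depth $d$. For every node $z$ of depth $i\ge1$ and every \emph{color} $c\in[q]$, independently, \emph{mark} $z$ with $c$ with probability $1/(d-i+1)$. Leaves are marked with all colors. On a fixed root-to-leaf path, the depths of the highest marks of the $q$ colors are independent and uniform in $[d]$.

The vertices of the graph $G$ are the nodes of $F$, and a \emph{satellite} $(z,c)$ for every non-leaf node $z$ and every color $c$. For a node $z$, let $p_c(z)=(y,c)$, where $y$ is the parent of the highest node marked with $c$ on the path from the root to $z$, inclusive. If there is no such node, let $p_c(z)=(z,c)$. The edges of $G$ are as follows.
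\begin{itemize}
\item The roots are joined in a path. Every non-leaf node is joined to its satellites, and to its parent if it has one.
\item Every leaf $x$ is joined to the root of its tree and to $p_1(x),\dots,p_q(x)$.
\end{itemize}

For $1\le i\le d$, let $S_i$ be the subgraph of $G$ induced by the nodes of depth less than $i$ and their satellites. It is a tree of maximum degree at most $2\Delta$ that does not depend on the marks, and
\begin{equation}\label{eq:skeleton}
m\le|V(S_i)|\le2km\Delta^{i-1}.
\end{equation}

\begin{lemma}\label{lem:tw}
The graph $G$ has at most $n$ vertices and treewidth at most $k$.
\end{lemma}
\begin{proof}
By~\eqref{eq:skeleton} there are at most $m\Delta^d+2km\Delta^{d-1}\le2m\Delta^d\le n$ vertices. We take a tree decomposition on $F$ together with the path on the roots. The bag of $z$ contains $z$, the root of its tree, its parent (or the preceding root, if $z$ is a root and there is one), and $p_1(z),\dots,p_q(z)$. It has at most $q+3=k+1$ vertices.

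The bags containing a given node of $F$ form a subtree. Consider a satellite $(z,c)$. If $p_c(z)=(z,c)$, it occurs in the bag of $z$ and in all bags in the subtrees of the children of $z$ marked with $c$, and these form a subtree. Otherwise it occurs in no bag so far and its only neighbor is $z$, so we attach a new bag $\{z,(z,c)\}$ to $z$. Now every edge lies in a bag.
\end{proof}

\subsection{The Entropy of a Label}

For each outcome of the marks, fix an embedding $\varphi$ of $G$ as an induced subgraph of $U$. Choose a uniformly random leaf of $F$, independently of the marks, and let $Z_0,\dots,Z_d$ be the path from its root to it. We consider its label $\Lambda=\varphi(Z_d)$ and, for $1\le i\le d$, the following random variables:
\begin{itemize}
\item $W_i$, the restriction of $\varphi$ to $S_i$;
\item $M_i$, the marks of all nodes of depth less than $i$;
\item $Y_i$, the set of colors whose highest mark on the path is at $Z_i$;
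\item $P_i=(W_i,M_i,Z_i)$.
\end{itemize}
We write $\Ent$ for entropy and $\MI$ for mutual information; see~\cite{CT06} for their basic properties.

\begin{lemma}\label{lem:chainrule}
$\Ent(\Lambda)\ge\log m+\sum_{i=1}^d\Ent(Y_i\mid P_i)$.
\end{lemma}
\begin{proof}
The only root adjacent to $Z_d$ is $Z_0$, so $Z_0$ is a function of $(\Lambda,W_1)$. It is uniform among $m$ roots and independent of $W_1$. Hence
\[
\Ent(\Lambda)\ge\Ent(\Lambda\mid W_1)=\Ent(Z_0\mid W_1)+\Ent(\Lambda\mid W_1,Z_0)\ge\log m+\Ent(\Lambda\mid P_1).
\]
A color $c$ belongs to $Y_i$ if and only if $\Lambda$ is adjacent in $U$ to $\varphi(Z_{i-1},c)$, and this vertex is determined by $P_i$. So $Y_i$ is a function of $(\Lambda,P_i)$, and
\[
\Ent(\Lambda\mid P_i)=\Ent(Y_i\mid P_i)+\Ent(\Lambda\mid P_i,Y_i).
\]
For $i<d$, both $P_i$ and $Y_i$ are functions of $P_{i+1}$, so the last term is at least $\Ent(\Lambda\mid P_{i+1})$. For $i=d$ it is nonnegative. The lemma follows by summing.
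\end{proof}

The next step is the standard argument that a short message says little about a random one of many independent inputs.

\begin{lemma}\label{lem:leak}
$\displaystyle\sum_{i=1}^d\Ent(Y_i\mid P_i)\ge q\log d-\sum_{i=1}^d\frac{\Ent(W_i)}{m\Delta^i}$.
\end{lemma}
\begin{proof}
We have $\Ent(Y_i\mid P_i)=\Ent(Y_i\mid M_i,Z_i)-\MI(Y_i;W_i\mid M_i,Z_i)$. The pair $(M_i,Z_i)$ determines $Y_1,\dots,Y_{i-1}$. Given this pair, each color outside these sets enters $Y_i$ independently with probability $1/(d-i+1)$. So $\Ent(Y_i\mid M_i,Z_i)=\Ent(Y_i\mid Y_1,\dots,Y_{i-1})$, and these terms sum to $\Ent(Y_1,\dots,Y_d)=q\log d$.

For each of the $m\Delta^i$ nodes $z$ of depth $i$, let $\xi_z$ be its set of marks. The node $Z_i$ is uniform and independent of the marks, and on the event $Z_i=z$ the set $Y_i$ is a function of $(\xi_z,M_i)$. Hence
\[
\MI(Y_i;W_i\mid M_i,Z_i)\le\frac1{m\Delta^i}\sum_z\MI(\xi_z;W_i\mid M_i).
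\]
The variables $\xi_z$ are independent given $M_i$. Therefore the sum is at most $\MI((\xi_z)_z;W_i\mid M_i)\le\Ent(W_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\lambda=\log(N/m)$. Lemma~\ref{lem:count} with $S=S_i$ and $D=2\Delta$ bounds the number of values of $W_i$. With~\eqref{eq:skeleton} it gives
\[
\Ent(W_i)\le2km\Delta^{i-1}\bigl(\lambda+\log(4e\Delta)\bigr).
\]
Since $\Ent(\Lambda)\le\log N$, Lemmas~\ref{lem:chainrule} and~\ref{lem:leak} yield
\[
\lambda\ge q\log d-\frac{2dk}{\Delta}\bigl(\lambda+\log(4e\Delta)\bigr).
\]
If $\lambda\le k\log k$, the subtracted term is at most $2(k\log k+\log(4ek^4))/k^2$, which is at most $4$ for $k\ge3$. If $\lambda>k\log k$, then $\lambda>q\log d$. In both cases $\lambda\ge q\log d-4$. Adding $\log m\ge\log n-4d\log k-2$ proves the theorem.
\end{proof}

\subsection{The Whole Range}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
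The upper bound is Theorem~\ref{thm:upper} if $\mu=k$, and Proposition~\ref{prop:large} otherwise. For the lower bound let $f=\log(N/n)$.

We first check that the bound $f=\Omega(k)$ of~\cite{GL07} holds for all $n>k\ge1$. The graph $U$ contains an independent set of size $n$ and a matching with $\lfloor n/2\rfloor$ edges, each of which has an end outside that set. So $N\ge\lfloor3n/2\rfloor\ge4n/3$. Next, consider the graphs on $[n]$ that consist of the path $1,2,\dots,n$ and any set of edges $ij$ with $2\le|i-j|\le k$. They have treewidth at most $k$ and maximum degree at most $2k$. There are $\sum_{j=2}^k(n-j)\ge(k-1)n/4$ optional edges, and distinct graphs have distinct induced embeddings in $U$. Lemma~\ref{lem:count} gives $f\ge(k-1)/4-\log(4ek)$. The two estimates together give $f\ge c_1k$ for an absolute constant $c_1>0$.

If $\mu\ge25$, let $d=\lfloor\sqrt\mu\rfloor$. Then $4d+1\le\mu$, so $2k^{4d}\le(k+1)^\mu\le n$. Also $d\log k\le\sqrt k\log k=O(k)$. Theorem~\ref{thm:lower} now gives $f\ge\frac12k\log\mu-c_2k$ for an absolute constant $c_2$. After increasing $c_2$, this also holds for $1\le\mu<25$. Hence
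\[
k\log(1+\mu)\le k+k\log\mu\le2f+(2c_2+1)k=O(f).\qedhere
\]
\end{proof}

\section{Concluding Remarks}

For $n\ge2^{4k+1}$, the additive term in the optimal label size lies between $(1-o(1))k\log k$ and $O(k\log k)$. We do not know the leading constant. In our scheme the whole term $k\log k$ comes from Theorem~\ref{thm:first}, applied to graphs with $\log\log n=O(k\log k)$; the hierarchy above them adds only $O(k)$ bits. The constant is therefore decided by graphs of that size.

The only non-explicit ingredient of the scheme is Lemma~\ref{lem:pack}, and it would be interesting to obtain the same label size with an efficient encoder and decoder. It also remains open whether planar graphs have labels of size $\log n+O(1)$~\cite{Rot26b}. Our count of types needs clusters with few ports, and so it does not extend to them directly.

\appendix

\section{Proofs for Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:clusters}]
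If the tree has at most $8t$ nodes, take it as one cluster. Otherwise root it and process the nodes bottom-up. Select a node $x$ if, after deleting the nodes selected so far from the subtree of $x$, the component of $x$ has more than $8t$ nodes. These components are disjoint, so at least one and at most $m/(8t)$ nodes are selected. Every component of the unselected nodes has at most $8t$ nodes.

Let $M$ be the closure of the selected set under lowest common ancestors. Taking the closure at most doubles the size, so $|M|\le m/(4t)$. The parts of the partition are the single nodes of $M$ and the components of the rest. Each component is adjacent to $M$, so there are at most $4|M|\le m/t$ parts. A single node has at most three exits. A component has at most one exit going up. It also has at most one going down, since two nodes of $M$ whose parents lie in the component would have their lowest common ancestor in it.
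\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:names}]
We use the following theorem of Bodlaender~\cite{Bod88}; see also~\cite{BH98}. Every graph with at most $m$ vertices and treewidth at most $w$ has a rooted tree decomposition of width at most $3w+2$ and depth $O(\log m)$, where the hidden constant is absolute.

Take such a decomposition of $H$. Its bags have at most $3\kappa$ vertices. Let $r(v)$ be the highest node whose bag contains $v$. Order the vertices by the position of $r(v)$ in a preorder traversal, breaking ties arbitrarily. This is $\prec$, and $\id(v)\in[0,m)$ is the rank of $v$ in it. If $y\in\Up(v)$, then $y$ and $v$ share a bag, so $r(y)$ is $r(v)$ or an ancestor of it, and $y$ lies in the bag of $r(v)$. This proves~(a).

For a vertex $y$, let $R(y)$ be the set of numbers $\id(v)$ such that $v\succeq y$ and $r(v)$ lies in the subtree of $r(y)$. It is an interval. Let $h(y)=\lfloor\log|R(y)|\rfloor$, and let $p(y)$ be the least multiple of $2^{h(y)}$ in $R(y)$. The key of $y$ encodes three numbers: $p(y)$, the depth of $r(y)$, and the rank of $y$ among the vertices $y'$ with $r(y')=r(y)$. There are $O(\kappa m\log m)$ possible keys. They are distinct for distinct vertices: if $\id(v)=p(y)$, then $r(y)$ is the node of the given depth on the path from the root to $r(v)$, and the rank then identifies $y$.

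Let $y\in\Up(v)\cup\{v\}$. Then $\id(v)\in R(y)$, so $|p(y)-\id(v)|<2^{h(y)+1}$. Given $\id(v)$ and $h(y)$, there are at most four candidates for $p(y)$. Hence $\key(y)$ is determined by $\id(v)$ and $O(\log\kappa+\log\log m)$ further bits. The name of $v$ consists of $\id(v)$, the number $|\Up(v)|$, these bits for each $y\in\Up(v)\cup\{v\}$ in order, and one bit per $y\in\Up(v)$ for adjacency in $H'$. Two vertices are adjacent in $H'$ if and only if the key of one occurs in the list of the other with its bit set.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
Let $\delta=\varepsilon/8$.

\emph{Rounding.} For $0<\eta\le1$ and an integer $y\ge1$, let $j\ge0$ be least with $(1+\eta)^j\ge y$, and put $\langle y\rangle_\eta=\lfloor(1+\eta)^j\rfloor$. Put $\langle0\rangle_\eta=0$. Then $y\le\langle y\rangle_\eta\le(1+\eta)y$. For $y\le2Q$ the exponent $j$, and so the rounded value, takes $O(\log\log Q+\log(1/\eta))$ bits.

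\emph{Hashing.} Let $D=\lceil\log(16Q^2)/\log(1+\delta)\rceil=O(\delta^{-1}\log Q)$. For $1\le m\le2Q$ let $M=\lfloor(1+\delta)m\rfloor$, so that $(1+\delta)(m-1)\le M\le4Q$. We claim that there is a function $h_m:[Q]\times[D]\to[M]$ such that any set of at most $m$ keys has choices $b(q)\in[D]$ for which the values $h_m(q,b(q))$ are distinct. Choose $h_m$ uniformly at random. By Hall's theorem, it fails only if for some $2\le s\le m$ there are $s$ keys all of whose values lie in a set of size $s-1$. This has probability at most
\[
\sum_{s=2}^mQ^sM^s\Bigl(\frac{s-1}{M}\Bigr)^{Ds}\le\sum_{s\ge2}\bigl(4Q^2(1+\delta)^{-D}\bigr)^s\le\sum_{s\ge2}4^{-s}<1.
\]
We fix one such function for each $m$. It depends only on $Q$, $\varepsilon$ and $m$.

\emph{Placement.} Group the keys of $K$ by the value $\langle z(q)\rangle_\delta$. There are at most $J=1+\lceil\log Q/\log(1+\delta)\rceil$ groups. For a group of $m_0$ keys with value $w$, let $m=\langle m_0\rangle_\delta$. Give the group a block of $\lfloor(1+\delta)m\rfloor$ consecutive intervals of length $w$, and assign distinct intervals of the block to its keys by $h_m$. The blocks have total length at most $(1+\delta)^3Z$. Place them one after the other, starting each block at $\langle y\rangle_{\delta/J}$, where $y$ is the end of the previous block, or $0$ for the first. The end of the last block is at most
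\[
(1+\delta/J)^J(1+\delta)^3Z\le e^{4\delta}Z\le(1+\varepsilon)Z.
\]
The hint of $q$ consists of $w$, $m$ and the start of its block, all three given as rounded values, and of the choice $b(q)$. It has $O(\log\log Q+\log(1/\varepsilon))$ bits, and together with $q$ it determines the interval of $q$.
\end{proof}

\end{document}
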